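\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Qbb{\mathbb{Q}}
\newcommand\Rbb{\mathbb{R}}
\newcommand\Zbb{\mathbb{Z}}
\newcommand\Ascr{\mathscr{A}}
\newcommand\Dscr{\mathscr{D}}
\newcommand\Tscr{\mathscr{T}}
\newcommand\Uscr{\mathscr{U}}
\newcommand\restr{{\upharpoonright}}
\newcommand\cat{{}^\smallfrown}
\newcommand\den[1]{[\![#1]\!]}
\newcommand\Sig{\Sigma^1_1}
\newcommand\Pii{\Pi^1_1}
\newcommand\Del{\Delta^1_1}
\newcommand\fpt{\mathsf{pt}}
\newcommand\fup{\mathsf{up}\,}
\newcommand\fdown{\mathsf{down}\,}
\newcommand\fex{\mathsf{ex}\,}
\newcommand\fbig{\mathsf{big}}
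\newcommand\flim{\mathsf{lim}\,}
\newcommand\fall{\mathsf{all}\,}
\newcommand\fnear{\mathsf{near}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\tp}{tp}
\numberwithin{equation}{section}

\title{On embeddings between Borel linear orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article shows that if one Borel linear order embeds into another, then it does so by a \emph{Borel} map.
The proof produces a complete invariant for embeddability.
From it we deduce that the Borel linear orders are better quasi-ordered by Borel embeddability,
that they form exactly $\aleph_1$ classes under Borel biembeddability,
and that embeddability between them is absolute for transitive models of set theory.
All of the results are theorems of ZFC.
\end{abstract}

\maketitle

\section{Introduction}

A linear order is \emph{$\sigma$-scattered} if it can be covered by countably many suborders, none of which contains a copy of $\Qbb$.
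The main fact about these orders is the following solution to Fra\"iss\'e's conjecture.

\begin{theorem} (Laver \cite{laver})
Embeddability is a better quasi-order on the $\sigma$-scattered linear orders.
\end{theorem}

Laver asked how the remaining linear orders behave, and the known answers depend heavily on the axioms of set theory.
Cummings, Eisworth, and Moore \cite{CEM} remark that, in practice, independence sets in as soon as one leaves the $\sigma$-scattered orders.

We will study a different enlargement of the class of countable orders.
A \emph{Borel linear order} is a Borel subset of a Polish space together with a linear ordering which is a Borel relation.
An \emph{embedding} is any strictly increasing map.
Even between Borel orders, an embedding may involve continuum many arbitrary choices,
and one might expect its existence to be sensitive to set theory as well.
We will prove that such choices can always be avoided.

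\subsection*{Mathematical and historical background}
The first instance of independence concerns sets of reals.
Under CH, no uncountable set of reals embeds into all of its uncountable subsets \cite{DM},
while in Baumgartner's model \cite{baumgartner} every set of $\aleph_1$ reals does.
Call a non-$\sigma$-scattered order \emph{minimal} if it embeds into each of its non-$\sigma$-scattered suborders.

\begin{theorem} (Lamei Ramandi and Moore \cite{LRM})
Relative to a supercompact cardinal, it is consistent that no non-$\sigma$-scattered order is minimal.
\end{theorem}

\begin{theorem} (Cummings, Eisworth, and Moore \cite{CEM})
In the constructible universe, every infinite successor cardinal is the size of a minimal non-$\sigma$-scattered order.
\end{theorem}

Shalev \cite{shalev} extended the second result to all uncountable regular cardinals which are not weakly compact.

The structure theory of Borel linear orders begins with the next two results.
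Powers of linear orders are always ordered lexicographically.

\begin{theorem} \label{HMS} (Harrington, Marker, and Shelah \cite{HMS})
Every Borel linear order has a Borel embedding into $2^\gamma$ for some countable ordinal $\gamma$.
\end{theorem}

\begin{theorem} \label{louveau} (Louveau \cite{louveau89})
If $L$ is a Borel linear order and $\xi<\omega_1$, then either $L$ has a Borel embedding into $2^{\omega\cdot\xi}$
or $2^{\omega\cdot\xi+1}$ has a continuous embedding into $L$.
\end{theorem}

Theorem \ref{louveau} implies that an embedding of a Borel order into $2^{\omega\cdot\xi}$ can be replaced by a Borel embedding.
The closest earlier work on comparing more general pairs of Borel orders addresses the Borel form of Fra\"iss\'e's conjecture
(see \cite[12.1]{miller}).

\begin{theorem} \label{LSR} (Louveau and Saint-Raymond \cite{LSR})
The Borel linear orders which embed into $\Rbb^2$ are well quasi-ordered by embeddability.
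The same holds for each $\Rbb^n$ under projective determinacy, and for $\Rbb^\omega$ under hyperprojective determinacy.
\end{theorem}

\subsection*{Main results}
Our main result applies to all Borel linear orders and needs no additional hypothesis.

\begin{theorem} \label{main}
If $L$ and $L'$ are Borel linear orders and $L$ embeds into $L'$, then there is a Borel embedding of $L$ into $L'$.
\end{theorem}

The corresponding statements for isomorphisms and for partial orders are both false; see Section \ref{concluding:sec}.
The proof of Theorem \ref{main} also gives the following.

\begin{theorem} \label{bqo_thm}
The Borel linear orders are better quasi-ordered by Borel embeddability.
They form exactly $\aleph_1$ classes under Borel biembeddability.
\end{theorem}

\begin{theorem} \label{absolute}
Let $N$ be a transitive model of ZFC containing codes for Borel linear orders $L$ and $L'$.
Then $L$ embeds into $L'$ if and only if $N$ satisfies that it does.
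\end{theorem}

Thus the basis problems which are undecidable for arbitrary orders always have a positive solution for Borel orders:
every class of Borel linear orders has finitely many members, one of which has a Borel embedding into any given member.

We will attach to each order a \emph{theory}, which is a downward closed subset of a better quasi-order of formulas.
An arbitrary embedding implies inclusion of the theories, and inclusion of the theories yields a Borel embedding.
Several ingredients are adapted from earlier work.
Section \ref{large:sec} is a version of Theorem \ref{louveau} for analytic families of intervals.
Section \ref{top:sec} is a nonseparable version of the method of Louveau's separation theorem \cite{louveau80}.
Our formulas combine the unbounded sums of \cite{laver} and \cite{montalban} with nested trees like those which
Kihara and Montalb\'an \cite{KM}, following Selivanov, use to describe Wadge degrees (see also \cite{KS}).
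The use of Wadge-type games in this subject goes back to \cite{vEMS} and \cite{LSR}.

\subsection*{Organization}
Section \ref{prelim:sec} fixes notation and collects standard tools.
Sections \ref{large:sec} and \ref{top:sec} analyze families and sequences of intervals.
Theories are defined in Section \ref{theory:sec}, where we show that all embeddings respect them.
Section \ref{fixed:sec} proves a fixed point lemma, which is used in Section \ref{build:sec} to construct Borel embeddings and prove the theorems above.
Section \ref{concluding:sec} discusses the limits of the results.

\section{Preliminaries} \label{prelim:sec}

The material in this section is standard.
We refer to \cite{simpson} for better quasi-orders, to \cite{kechris}, \cite{moschovakis}, and \cite{sacks} for descriptive set theory,
and to \cite{jech} for forcing.

An \emph{array} in a quasi-order $Q$ is a Borel map $F:[A]^\omega\to Q$ with countable range, where $A\subseteq\omega$ is infinite and $Q$ is discrete.
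It is \emph{bad} if $F(B)\not\leq F(B^-)$ for all $B$, where $B^-:=B\setminus\{\min B\}$.
If there is no bad array, $Q$ is a \emph{better quasi-order} (bqo).
By the Galvin--Prikry theorem, we may shrink $A$ so as to decide any Borel property of $B$.
For an array of ordinals we may thus arrange that $F(B)\leq F(B^-)$ always holds.

We will use the \emph{minimal bad array lemma}.
Suppose that $<'$ is a well-founded partial order contained in $\leq$ and $F$ is bad.
Then, after shrinking $A$, there is a bad array $G\leq' F$ such that no restriction of $G$ has a bad array pointwise $<'$ below it.

A \emph{downset} is a downward closed set.
The downsets of a bqo form a bqo under inclusion, and in particular are well-founded.
Each is the complement of the upward closure of a finite set, so a countable bqo has countably many downsets.

The following facts will be used by name.
\begin{itemize}
\item \emph{Reflection.}
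If a property is $\Pii(z)$ on $\Sig(z)$, then every $\Sig(z)$ set with the property has a $\Del(z)$ superset with the property.
\item \emph{Selection.}
If $A$ is $\Sig(z)$, $R$ is $\Pii(z)$, and every $w\in A$ has an $n\in\omega$ with $R(w,n)$, then such an $n$ can be chosen by a $\Del(z)$ function.
Often $n$ will code a $\Del(z,w)$ object.
\item \emph{Novikov separation.}
If the intersection of countably many analytic sets is contained in a Borel set $C$, then they have Borel supersets whose intersection is contained in $C$.
\item \emph{Uniformization.}
Analytic relations have $C$-measurable uniformizations.
The $C$-measurable maps are Baire measurable and closed under composition.
\end{itemize}

Fix an infinite countable ordinal $\gamma$, put $K:=2^\gamma$, and fix a Borel set $X\subseteq K$.
Choose a real $r$ such that $X$ is $\Del(r)$ and $\gamma+2$, with its order and partial addition, has an $r$-recursive presentation.
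\emph{All effective notions are relative to $r$}, which we suppress.

A \emph{cut} is an initial segment of $K$.
Given a cut $c$, define $a\in K$ recursively by
\begin{equation} \label{digits}
a(\xi)=1 \iff (a\restr\xi)\cat 1\cat 00\ldots\in c.
\end{equation}
Then $c$ is $\{b:b<a\}$ or $\{b:b\leq a\}$, so cuts are coded by points of $K\times 2$.
A cut which is a $\Del(z)$ set has a $\Del(z)$ code, uniformly, and the code provides a countable cofinal subset of the cut.

An \emph{interval} is a pair of cuts $c\subseteq c'$, which we think of as the set $c'\setminus c$.
It is \emph{trivial} if it has at most one point.
Inclusion of intervals is defined in terms of their cuts, and $I<J$ means that the right cut of $I$ is included in the left cut of $J$.
We let $Y$ be the set of all sequences $y(0)\supseteq y(1)\supseteq\cdots$ of intervals.
For $y\in Y$, the interval $\lim y$ is the intersection of the terms; it is a $\Del$ function of $y$.
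A finite initial part $p$ of an element of $Y$ is a \emph{position}, and $[p]$ is the set of its extensions in $Y$.

Let $\lambda$ be the least nonrecursive ordinal.
A point $w$ is \emph{low} if $\omega_1^w=\lambda$.
The set of low points is both $\Sig$ and Borel.
By Gandy's basis theorem, if $p$ is low then every nonempty $\Sig(p)$ set has a low element.
A low point outside a $\Sig$ set $A$ lies in a $\Del$ set disjoint from $A$, since its $\Pii$ rank is below $\lambda$.
In particular, the low elements of $A$ form a Borel set.
The next lemma is a form of Kreisel compactness.

\begin{lemma} \label{compact}
Let $p$ be low, let $P\subseteq\omega$ be $\Pii$, and let $A$ and $A_i$ $(i<\omega)$ be uniformly $\Sig(p)$.
If $A\cap\bigcap_{i\in H}A_i\neq\emptyset$ for every $\Del$ set $H\subseteq P$, then $A\cap\bigcap_{i\in P}A_i$ has a low element.
\end{lemma}

\begin{proof}
Take uniformly recursive linear orders $R_i$ such that $R_i$ is well-founded exactly when $i\in P$.
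For a recursive linear order $R$, let $P_R$ be the set of $i\in P$ such that $R$ does not embed into $R_i$.
This set is uniformly $\Pii$.
It is $\Del$ if $R$ is well-founded, and it equals $P$ otherwise.
The set of indices of those $R$ with $A\cap\bigcap_{i\in P_R}A_i\neq\emptyset$ is $\Sig(p)$ and contains all well-founded $R$.
Since $\omega_1^p=\lambda$, boundedness implies that it contains an ill-founded $R$.
Now apply Gandy's theorem.
\end{proof}

By a \emph{model} we mean a countable elementary submodel $M$ of a sufficiently correct $V_\theta$, containing the parameters fixed above.
We identify $M$ with its transitive collapse when forcing over it.
A real $w$ is \emph{generic over $M$} if it lies in some set forcing extension of $M$.
In that case $M[w]$ is itself a forcing extension of $M$.

\begin{lemma} \label{generic}
Let $M$ be a model and $W\in M$ a coanalytic relation.
The set of $w$ which are generic over $M$ and satisfy $(w,e)\in W$ for some $e\in M[w]$ is Borel.
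On this set, $e$ can be chosen as a Borel function of $w$.
\end{lemma}

\begin{proof}
Consider the countably many pairs $(\mathbb B,\dot w)$ such that, in $M$, $\mathbb B$ is a complete Boolean algebra generated by the values of the statements $n\in\dot w$.
A generic filter which evaluates $\dot w$ as $w$ is recovered from $w$ by a fixed recursion of countable length.
Hence the generic reals form a Borel set, on which countably many Borel functions list the reals of $M[w]$.
For $e\in M[w]$, we have $(w,e)\in W$ exactly when the rank of $(w,e)$ is less than the height of $M$, which is a Borel condition.
\end{proof}

\section{Large families of intervals} \label{large:sec}

In this section we show that an analytic family of intervals either contains a long increasing subfamily or can be cut up by a Borel map.

\begin{definition}
For $\beta\geq1$, a family $S$ of intervals is \emph{$\beta$-large} if it has nonempty members $J_u$ $(u\in\Qbb^\beta)$ such that $u<v$ implies $J_u<J_v$.
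\end{definition}

No family is $(\gamma+1)$-large.
Indeed, given a monotone map $\Qbb^{\gamma+1}\to K$, we can recursively choose $u\in\Qbb^\gamma$ so that
the images of all extensions of $u\restr\xi$ agree below $\xi$.
The map is then constant on the extensions of $u$.

\begin{proposition} \label{large}
Let $1\leq\beta\leq\gamma+1$ and let $S$ be a $\Sig(z)$ family of intervals.
\begin{enumerate}
\item \label{large_def} The assertion that $S$ is $\beta$-large is $\Sig$ in $z$, $\beta$, and an index for $S$.
\item \label{large_wit} If $S$ is $\beta$-large, the witnesses $J_u$ can be chosen as a $C$-measurable function of $z$, $u$, and the index.
\item \label{large_cut} If $S$ is not $\beta$-large, there is a monotone $\Del(z)$ map $K\to\Qbb^\beta$ which is not constant on any nontrivial member of $S$.
\end{enumerate}
\end{proposition}

The proof is by induction, and its limit case uses notions which we will need again.
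Let $\alpha\leq\gamma+1$ be infinite and additively indecomposable.
Fix a recursive nondecreasing sequence $\beta_m$ $(m\geq1)$ of nonzero ordinals cofinal in $\alpha$, consisting of limit ordinals if $\alpha>\omega$.
Its sum is $\alpha$.
A family is \emph{$\alpha$-small} if it fails to be $\beta$-large for some $\beta<\alpha$.

\begin{definition}
$\Omega^z_\alpha$ is the set of $y\in Y$ such that for every $n$ and every $\alpha$-small $\Del(z,y\restr n)$ family $S$, there is an $m\geq n$ with $y(m)\notin S$.
We omit $z$ when it is recursive.
\end{definition}

\begin{definition}
An \emph{$\alpha$-resolution} assigns a monotone map $\pi_p:K\to\Qbb^{\beta_m}$ to each position $p$ of length $m\geq1$.
The \emph{children} of $p$ are the positions $p\cat J$, where $J$ is a nonempty fiber of the restriction of $\pi_p$ to the last term of $p$.
A \emph{branch} is an $x\in Y$ with no trivial terms such that $x\restr(m+1)$ is a child of $x\restr m$ for all $m\geq1$.
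\end{definition}

\begin{lemma} \label{omega}
Suppose that Proposition \ref{large} holds below $\alpha$.
Then $\Omega_\alpha^z$ is uniformly $\Sig(z)$ and the following are true:
\begin{enumerate}
\item \label{split}
Let $A\subseteq\Omega^z_\alpha\cap[p]$ be nonempty and $\Sig(z,p)$, and let $1\leq\beta<\alpha$.
There are proper extensions $p_u$ $(u\in\Qbb^\beta)$ of $p$ with $A\cap[p_u]\neq\emptyset$, whose last terms are nonempty and increase with $u$.
They can be chosen $C$-measurably in all parameters.
\item \label{fusion}
If $y\in\Omega^z_\alpha$, $S$ is $\Sig(z,y\restr n)$, and $\lim y$ includes a nonempty member of $S$, then $S$ is $\alpha$-large.
The witnesses can be chosen $C$-measurably.
\item \label{converse}
If $S$ is $\alpha$-large, then the limit of some $y\in\Omega^z_\alpha$ includes a nonempty member of $S$.
\item \label{resolve}
If $z'$ computes $z$ and $A$ is a $\Sig(z')$ set disjoint from $\Omega_\alpha^z$, then some $\Del(z')$ $\alpha$-resolution has no branch in $A$.
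\end{enumerate}
\end{lemma}

\begin{proof}
The complexity of $\Omega^z_\alpha$ follows from the fact that being a code for an $\alpha$-small $\Del$ family is a $\Pii$ condition.

For (\ref{split}), consider the family $\{y(m):y\in A,\ m\geq|p|\}$.
If it were not $\beta$-large, reflection would put it inside an $\alpha$-small $\Del(z,p)$ family, contradicting $\emptyset\ne A\subseteq\Omega^z_\alpha$.
Now use Proposition \ref{large}(\ref{large_wit}) and uniformization.

For (\ref{fusion}), let $A$ be the set of elements of $\Omega_\alpha^z\cap[y\restr n]$ whose limit includes a nonempty member of $S$.
Write $A$ as the projection of a $\Pi^0_1(z,y\restr n)$ set $F$ of pairs $(y',w)$ with $w\in\omega^\omega$.
By recursion on $m$, use (\ref{split}) to choose for $u\in\Qbb^{\beta_1+\cdots+\beta_m}$ a position $p_u$ and a $w_u\in\omega^m$
such that $(p_u,w_u)$ extends to an element of $F$.
We require that these pairs properly extend the earlier ones and that the last terms of the $p_u$ increase with $u$.
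Each $u\in\Qbb^\alpha$ then determines an element of $A$, and we select a nonempty member of $S$ inside its limit.

For (\ref{converse}), let $J_u$ $(u\in\Qbb^\alpha)$ witness largeness.
For $s\in\Qbb^{<\alpha}$, let $H_s$ be the convex hull of the $J_u$ with $s\subseteq u$.
No family $\{H_{s'}:s\subseteq s'\}$ is $\alpha$-small.
By bookkeeping, we can thus choose $s_0\subseteq s_1\subseteq\cdots$ so that $y(m):=H_{s_m}$ defines an element of $\Omega^z_\alpha$.
Then $J_u\subseteq\lim y$ for any $u$ which extends every $s_m$.

For (\ref{resolve}), let $R$ be the $\Pii(z)$ set of triples $(p,c,j)$ such that $c$ codes a $\Del(z,p)$ family which is not $\beta_j$-large.
Every $y\in A$ has a triple $(y\restr n,c,j)\in R$ whose family contains $y(m)$ for all $m\geq n$.
By selection and separation, these triples can be taken from a $\Del(z')$ set $R_0\subseteq R$.
For each triple in $R_0$, select a map as in Proposition \ref{large}(\ref{large_cut}).
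List all triples $(n,c,j)$ as $(n_m,c_m,j_m)$ $(m\geq1)$, with $n_m,j_m\leq m$.
If $|p|=m$, let $\pi_p$ be the map selected for $(p\restr n_m,c_m,j_m)$, padded with zeros.
If that triple is not in $R_0$, let $\pi_p$ be constant.
For a branch $x$, the map $\pi_{x\restr m}$ is constant on the nontrivial interval $x(m)$, so $x(m)$ is outside the corresponding family.
Hence $x\notin A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
First let $\beta=1$, where only (\ref{large_cut}) requires an argument.
Let $A\subseteq2^{<\gamma}$ consist of the longest common initial parts of the nontrivial members of $S$.
No set of pairwise incomparable elements of $A$ has lexicographic order type $\Qbb$.
By reflection, we may enlarge $A$ to a $\Del(z)$ set with this property.
Let $W$ be the set of minimal elements of $2^{\leq\gamma}$ which have no extension in $A$.
The cones determined by $W$ partition $K$, and none of them includes a nontrivial member of $S$.

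We claim that $W$ is countable.
Call a sequence \emph{heavy} if it has uncountably many extensions in $W$.
The heavy extensions of a heavy sequence $s$ cannot form a chain, for then $s$ would have only countably many minimal non-heavy extensions.
So if $W$ were uncountable, the heavy sequences would include a copy of $2^{<\omega}$, and hence an antichain of type $\Qbb$.
This is impossible, as every heavy sequence has an extension in $A$.
It follows that $A$ is also countable.
Countable $\Del(z)$ sets have $\Del(z)$ enumerations, so $W$ is $\Del(z)$ and has a $\Del(z)$ embedding into $\Qbb$.
This gives the required map.

Next suppose $\beta=\delta+\varepsilon$ with $\delta,\varepsilon<\beta$.
Let $S'$ be the set of intervals $J$ such that the members of $S$ inside $J$ form an $\varepsilon$-large family.
Then $S$ is $\beta$-large if and only if $S'$ is $\delta$-large, which gives (\ref{large_def}) and (\ref{large_wit}).
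For (\ref{large_cut}), take a map $K\to\Qbb^\delta$ for $S'$.
None of its fibers is in $S'$.
We may therefore select for each fiber $J$ a map $K\to\Qbb^\varepsilon$ for the members of $S$ inside $J$, and concatenate.

Finally, suppose $\beta=\alpha$ is infinite and indecomposable.
Let $A$ be the set of $y\in Y$ whose limit includes a nonempty member of $S$.
By Lemma \ref{omega}, $S$ is $\alpha$-large if and only if $A$ meets $\Omega^z_\alpha$, and we obtain (\ref{large_def}) and (\ref{large_wit}).
If the two sets are disjoint, take a $\Del(z)$ resolution with no branch in $A$.
Given $a\in K$, start from $\langle K\rangle$, follow the children containing $a$, and concatenate the values $\pi_p(a)$.
This defines a map as in (\ref{large_cut}).

The $\Sig$ definitions in the three cases are given effectively from the earlier ones, so the recursion theorem yields uniformity in $\beta$.
\end{proof}

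\section{Topologies on sequences of intervals} \label{top:sec}

\begin{definition}
For $\eta<\lambda$, the topology $\tau_\eta$ on $Y$ is defined by recursion.
Its basic sets are the sets $[p]$, together with the $\Sig(p)$ subsets of $[p]$ which are $\tau_\zeta$-closed for some $\zeta<\eta$.
Closure in $\tau_\eta$ is denoted by $\cl_\eta$.
\end{definition}

The same definition on $\omega^\omega$, relative to an oracle $z$, gives the topologies $\tau^z_\eta$ of \cite{louveau80}.
The next two lemmas hold for them as well.
Notice that $\cl_\eta A=\bigcap_{\zeta<\eta}\cl_\zeta A$ when $\eta$ is a limit ordinal.

\begin{lemma} \label{metric}
The topology $\tau_\eta$ is generated by $\tau_0$ and countably many sets, each of which is $\tau_\zeta$-closed for some $\zeta<\eta$.
It is completely metrizable, and every $\tau_{\eta+1}$-closed set is a $G_\delta$ in $\tau_\eta$.
\end{lemma}

\begin{proof}
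Fix $n$, $i$, and $\zeta<\eta$.
Form the union, over $p$ of length $n$, of the $i$th $\Sig(p)$ subset of $[p]$, omitting those which are not $\tau_\zeta$-closed.
This union is $\tau_\zeta$-closed because the sets $[p]$ form a clopen partition.
These unions generate $\tau_\eta$ over $\tau_0$.
The topology $\tau_0$ is completely metrizable, and this property is preserved by adjoining a closed set and by countable joins of refinements
(the proofs in \cite[\S13]{kechris} do not use separability for this).
Finally, a $\tau_{\eta+1}$-open set is a countable union of $\tau_\eta$-locally closed sets.
\end{proof}

\begin{lemma} \label{closure}
Let $A\subseteq[p]$ be $\Sig(p)$.
\begin{enumerate}
\item \label{nbhd} Every $y\in[p]\setminus\cl_\eta A$ has a basic $\tau_\eta$-neighborhood which misses $A$ and is a $\Del(y\restr n)$ subset of $[y\restr n]$ for some $n\geq|p|$.
\item \label{cl_def} The set $\cl_\eta A$ is $\Sig(p)$, uniformly in $p$, an index for $A$, and a notation for $\eta$.
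\item \label{cl_sep} If $A'$ is a $\Sig(p)$ set disjoint from $\cl_\eta A$, then some $\tau_\eta$-closed $\Del(p)$ subset of $[p]$ contains $A$ and misses $A'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $\eta$.
For (\ref{nbhd}), take a basic neighborhood $U$ of $y$ which misses $A$ and has parameter $y\restr n$, where $n\geq|p|$.
Either $U=[y\restr n]$, or we can apply (\ref{cl_sep}) at a lower level to $U$ and $A$.

Let $R$ be the set of pairs $(p',c)$ such that $p'$ extends $p$ and $c$ codes a $\Del(p')$ basic $\tau_\eta$-subset of $[p']$ which misses $A$.
A $\Del(p')$ set $U$ is $\tau_\zeta$-closed when $\cl_\zeta U\subseteq U$, so $R$ is $\Pii(p)$ by induction.
By (\ref{nbhd}), $[p]\setminus\cl_\eta A$ is the union of the sets coded in $R$.
This proves (\ref{cl_def}), with uniformity coming from the recursion theorem.
For (\ref{cl_sep}), selection and separation give a $\Del(p)$ subset of $R$ whose sets cover $A'\cap[p]$.
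Remove their union from $[p]$.
\end{proof}

\begin{lemma} \label{low_closure}
If $A$ is $\Sig$, $y$ is low, and $y\in\cl_\eta A$ for all $\eta<\lambda$, then $y\in A$.
\end{lemma}

\begin{proof}
Otherwise $y$ lies in a $\Del$ set disjoint from $A$.
That set is lightface $\Sigma^0_{1+\eta}$ for some $\eta<\lambda$, and such sets are $\tau_\eta$-open by induction on $\eta$.
\end{proof}

The next lemma will let us return to a separable setting.
A \emph{cylinder} is a set $[P]:=\bigcup_{p\in P}[p]$, where $P$ is a Borel set of positions of a single length.
Let $\mathbf P_0$ consist of the countable intersections of cylinders.
For $\eta>0$, let $\mathbf P_\eta$ consist of the countable intersections of complements of sets in $\bigcup_{\zeta<\eta}\mathbf P_\zeta$.

\begin{lemma} \label{separate}
If $A$ is $\Sig$ and $A'$ is an analytic set disjoint from $\cl_\eta A$, then some set in $\mathbf P_\eta$ contains $A$ and misses $A'$.
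\end{lemma}

\begin{proof}
We use induction on $\eta$.
Each $y\in A'$ has a neighborhood as in Lemma \ref{closure}(\ref{nbhd}).
By selection, we may split $A'$ into countably many analytic pieces and assume that the length $n$, the code, and the level of this neighborhood do not depend on $y$.
If the neighborhood is $[y\restr n]$, then separation gives a cylinder which contains $A'$ and misses $A$.

Otherwise it is $\tau_\zeta$-closed for a fixed $\zeta<\eta$.
Let $U_p\subseteq[p]$ be the set defined from $p$ by the $\Sig$ half of the code, and put $F:=\bigcup_{|p|=n}\cl_\zeta U_p$.
Then $F$ is $\Sig$, is $\tau_\zeta$-closed, and contains $A'$.
By separation there is a cylinder $[P]\supseteq A'$ with $F\cap A\cap[P]=\emptyset$.
By induction, some $C\in\mathbf P_\zeta$ contains $F$ and misses $A\cap[P]$.
The complement of $C\cap[P]$ is as required.
\end{proof}

Let $N$ be a nonempty set of positions which is closed under initial parts, and let $Y_N$ be the set of $y\in Y$ all of whose finite initial parts are in $N$.
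We call $N$ \emph{rich} if, for each $p\in N$, every nonempty $\Sig(p)$ subset of $[p]$ meets $Y_N$.
The traces of these sets generate the \emph{Gandy--Harrington topology} on $Y_N$, which refines every $\tau_\eta$.
The word ``comeager'' for subsets of $Y_N$ refers to this topology.

\begin{lemma} \label{baire}
Suppose that $N$ is rich.
\begin{enumerate}
\item $Y_N$ is a Baire space in the Gandy--Harrington topology.
\item Let $G$ be comeager in an open set $O\subseteq Y_N$.
Let $\sigma$ map $G$ into $Y$ or $\omega^\omega$, equipped with the topologies above for any oracle.
If $\sigma$ is continuous at level $0$, then its restriction to some comeager subset of $O$ is continuous at every level $\eta$ for which both topologies are defined.
\end{enumerate}
\end{lemma}

\begin{proof}
Given dense open sets $D_n$ and a nonempty basic set, choose inside it decreasing nonempty basic sets $A_n\subseteq[p_n]$,
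with $p_n\in N$ of increasing length and $A_n\cap Y_N\subseteq D_n$.
Write each $A_n$ as the projection of an effectively closed set.
At every later step, shrink the current set to those points which have a witness for $A_n$ extending a specified finite sequence, one digit longer each time.
Then $\bigcup_np_n$ belongs to every $A_n$.

For the second assertion, suppose that $\sigma$ is already continuous below level $\eta$.
Consider one of the countably many generators from Lemma \ref{metric}, closed at level $\zeta<\eta$.
Its preimage is $F\cap G$ for some $\tau_\zeta$-closed set $F$.
Remove from $G$ the Gandy--Harrington boundary of $F\cap Y_N$, which is nowhere dense.
Any remaining point of $F$ lies in a basic set $A$ with $A\cap Y_N\subseteq F$.
Richness implies $Y_N\cap\cl_\zeta A\subseteq F$, and $\cl_\zeta A$ is $\tau_\eta$-open by Lemma \ref{closure}.
So the preimage has become relatively $\tau_\eta$-open.
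Altogether only countably many nowhere dense sets are removed.
\end{proof}

\section{The theory of an interval} \label{theory:sec}

We are now ready to define our invariant.

\begin{definition}
\emph{Interval formulas} and \emph{sequence formulas} are generated as follows, with all sets countable.
\begin{itemize}
\item $\fpt$ is an interval formula, and so is $\varphi+\varphi'$ if $\varphi$ and $\varphi'$ are.
\item If $\Gamma$ is a set of interval formulas, then $\bigwedge\Gamma$, $\fup\Gamma$, and $\fdown\Gamma$ are interval formulas.
\item $\fbig_\alpha$, $\flim\varphi$, and $\fall\varphi$ are sequence formulas, called \emph{atoms}.
Here $\alpha\leq\gamma+1$ is infinite and indecomposable, and $\varphi$ is an interval formula.
\item If $\Gamma$ is a set of sequence formulas and $\eta<\omega_1$, then $\fnear_\eta\Gamma$ is a sequence formula and $\fex\Gamma$ is an interval formula.
\end{itemize}
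\end{definition}

We define relations $\preceq$ and $\trianglelefteq$ by recursion.
Say that $\Gamma'$ \emph{dominates} $\Gamma$ if every member of $\Gamma$ is $\preceq$ some member of $\Gamma'$.
For sets of sequence formulas, $\Gamma\trianglelefteq\Gamma'$ means that either $\Gamma'$ dominates $\Gamma$,
or $\Gamma\trianglelefteq\Gamma''$ for some $\fnear_\eta\Gamma''\in\Gamma'$.
For formulas, $\chi\preceq\chi'$ holds in the following two cases.
\begin{itemize}
\item The main connectives agree, the subscript of $\chi$ (if any) is at most that of $\chi'$, and corresponding arguments are related.
Single formulas are compared by $\preceq$, sets of interval formulas by domination, and sets of sequence formulas by $\trianglelefteq$.
\item Both are interval formulas, and $\chi\preceq\chi''$ for an interval formula $\chi''$ occurring properly in $\chi'$.
\end{itemize}
A routine induction shows that both relations are reflexive and transitive.

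\begin{lemma} \label{formulas_bqo}
The formulas are better quasi-ordered by $\preceq$.
\end{lemma}

\begin{proof}
We first show that from a $\trianglelefteq$-bad array of sets we can extract a bad array of interval formulas occurring in its values.
Rank the sets by the transitive closure of the relation ``$\fnear_\eta\Gamma\in\Gamma'$ for some $\eta$,'' and pass to a minimal bad array $F$ below the given one.
Choose $\psi(B)\in F(B)$ which is not below any member of $F(B^-)$.
The array $\psi$ is bad, and we may assume that its main connective is constant and that its subscripts do not decrease from $B$ to $B^-$.
The connective is therefore not $\fbig$, and the arguments form a bad array.
By minimality, the connective is not $\fnear$.
So it is $\mathsf{lim}$ or $\mathsf{all}$, and the arguments are as desired.

Now suppose that there is a bad array of interval formulas.
Take one which is minimal for the subformula relation and has constant main connective.
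This connective is not $\fpt$.
For $+$, one of the two summands gives a bad array on a restriction.
For $\bigwedge$, $\mathsf{up}$, and $\mathsf{down}$, choose an undominated member as above.
For $\mathsf{ex}$, apply the first paragraph.
Each case contradicts minimality.
Hence the interval formulas form a bqo, and therefore so do the sets of sequence formulas and the sequence formulas.
\end{proof}

Let $\Phi$ and $\Psi$ be the sets of interval and sequence formulas which have $\Del$ syntax trees, with ordinals given by recursive notations.
We identify them with $\Pii$ sets of integer codes.
They are closed under applying the connectives to $\Del$ sets of codes, and $\preceq$ agrees on them with a $\Sig$ relation.

\begin{definition}
Satisfaction of formulas in $\Phi$ by an interval $I$ is defined by the following clauses, with $\bigwedge$ read as conjunction.
\begin{itemize}
\item $I\models\fpt$ if $I$ meets $X$.
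\item $I\models\varphi+\varphi'$ if $I$ has subintervals $J<J'$ with $J\models\varphi$ and $J'\models\varphi'$.
\item $I\models\fup\Gamma$ if $I$ has subintervals $J_0<J_1<\cdots$ such that each member of $\Gamma$ holds in infinitely many $J_n$.
For $\fdown\Gamma$ we use $J_0>J_1>\cdots$.
\item $I\models\fex\Gamma$ if there is a $y\in\den{\Gamma}_0$ with $y(0)\subseteq I$.
\end{itemize}
Here $\den\Gamma_\xi:=\bigcap_{\psi\in\Gamma}\den\psi_\xi$, and the sets $\den\psi_\xi\subseteq Y$ are defined for $\psi\in\Psi$ and $\xi<\lambda$ by
\begin{align*}
\den{\fbig_\alpha}_\xi&:=\{y\in\Omega_\alpha:\text{every $y(n)$ meets $X$}\},\\
\den{\flim\varphi}_\xi&:=\{y:\lim y\models\varphi\},\\
\den{\fall\varphi}_\xi&:=\{y:y(n)\models\varphi\text{ for all }n\},\\
\den{\fnear_\eta\Gamma}_\xi&:=\cl_{\xi+\eta}\den\Gamma_{\xi+\eta}.
\end{align*}
We put $\Th(I):=\{\varphi\in\Phi:I\models\varphi\}$ and $\tp_\xi(y):=\{\psi\in\Psi:y\in\den\psi_\xi\}$.
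\end{definition}

By Lemmas \ref{omega} and \ref{closure} and the recursion theorem, satisfaction is uniformly $\Sig$.
Clearly $J\subseteq I$ implies $\Th(J)\subseteq\Th(I)$.
An interval which satisfies $\varphi$ also satisfies every interval formula occurring in $\varphi$, since taking closures does not introduce new values of $y(0)$.
A simultaneous induction now shows that $\Th(I)$ is a downset and that, for $\xi\leq\xi'$,
\[
\psi\preceq\psi'\ \Longrightarrow\ \den{\psi'}_{\xi'}\subseteq\den\psi_\xi,
\qquad
\Gamma\trianglelefteq\Gamma'\ \Longrightarrow\ \den{\Gamma'}_{\xi'}\subseteq\cl_\xi\den\Gamma_\xi.
\]
Thus $\tp_\xi(y)$ is a downset which decreases as $\xi$ grows.

Let $\Dscr$ and $\Tscr$ be the countable bqos of downsets of $\Phi$ and $\Psi$, respectively.
Each of their members has the form $d_F:=\{\chi:\text{no element of $F$ is}\preceq\chi\}$ for a finite set $F$, and $d_F$ is uniformly $\Pii$.
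Consequently ``$d_F\subseteq\Th(I)$'' is $\Sig$ and ``$\Th(I)\subseteq d_F$'' is $\Pii$, and likewise for $\tp_\xi$.

Let $e$ be a downset of $\Dscr$ or $\Tscr$, and let $d^1,\ldots,d^k$ be the minimal elements of its complement.
Then $d_F\in e$ exactly when $F$ meets every $d^j$.
Hence
\begin{equation} \label{second_order}
\{F:d_F\in e\}\text{ is }\Pii.
\end{equation}

The next proposition makes no definability assumption on the embedding.

\begin{proposition} \label{invariance}
If $X\cap I$ embeds into $X\cap J$, then $\Th(I)\subseteq\Th(J)$.
Moreover, if $I\models\fex\Gamma$ and $s$ is a position whose last term is $J$, then $[s]$ meets $\den\Gamma_0$.
\end{proposition}

\begin{proof}
Let $f$ be the embedding.
Send a cut $c$ to the least cut containing $f[X\cap I\cap c]$ and the left cut of $J$.
This induces a map $H\mapsto\hat H$ from subintervals of $I$ to subintervals of $J$ which preserves $\subseteq$ and $<$.
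Also, $f$ embeds $X\cap H$ into $X\cap\hat H$.
We prove that formulas are preserved by induction, for all $I$, $J$, and $f$ at once.
Only $\fex\Gamma$ presents any difficulty.

Let $s$ be empty or as in the statement.
On the $\tau_0$-clopen set $O:=\{y:y(0)\subseteq I\}$, define the $\tau_0$-continuous map
\[
\sigma(y):=s\cat\langle\widehat{y(0)},\widehat{y(1)},\ldots\rangle.
\]
By induction, $\sigma$ preserves the atoms $\flim\varphi$ and $\fall\varphi$ occurring in $\Gamma$.

We claim that $\sigma$ preserves $\fbig_\alpha$ outside a meager set.
Fix $n$ and a code $c$.
Let $A\subseteq O\cap\den{\fbig_\alpha}_0\cap[p]$ be nonempty and $\Sig(p)$, where $|p|\geq n$.
The position $\sigma(y)\restr n$ is constant on $A$; suppose that, relative to it, $c$ codes an $\alpha$-small family $S$.
By Lemma \ref{omega}(\ref{split}), the family $\{y(m):y\in A,\ m\geq|p|\}$ is not $\alpha$-small.
Its members meet $X$, so their images are nonempty and do not form an $\alpha$-small family either.
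Thus one of the images is outside $S$.
This shows that the requirement given by $n$ and $c$ fails for $\sigma(y)$ only on a nowhere dense subset of $O\cap\den{\fbig_\alpha}_0$, proving the claim.

By Lemma \ref{baire}, there is a comeager $G\subseteq O$ on which $\sigma$ preserves all of these atoms and is continuous at every level.
For any $\Sig$ set $A$, the set $A\cap G$ is $\tau_\eta$-dense in $A\cap O$.
Hence $\sigma[A\cap G]\subseteq A$ implies $\sigma[G\cap\cl_\eta A]\subseteq\cl_\eta A$.
By induction on the sequence formulas in $\Gamma$, $\sigma$ maps $G\cap\den\Gamma_0$ into $\den\Gamma_0$.
If $I\models\fex\Gamma$, then $G\cap\den\Gamma_0$ is nonempty, and both conclusions follow.
\end{proof}

\begin{remark} \label{oracles}
This proof does not require $I$ and $J$ to be evaluated with the same $X$ and $r$.
It applies to any formula which is $\Del$ in both oracles.
In particular, the truth of an interval formula does not depend on the oracle.
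\end{remark}

\begin{lemma} \label{transfer}
Suppose that $I'$ is low and $\Th(I)\subseteq\Th(I')$.
\begin{enumerate}
\item \label{tr_two} If $J_0<J_1$ are subintervals of $I$, then $I'$ has low subintervals $H_0<H_1$ with $\Th(J_i)\subseteq\Th(H_i)$.
\item \label{tr_omega} The same holds for infinite increasing or decreasing sequences of subintervals.
\item \label{tr_seq} If $x\in Y$ and $x(0)\subseteq I$, there is a low $y\in Y$ with $y(0)\subseteq I'$ and $\tp_0(x)\subseteq\tp_0(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Gamma_i\subseteq\Th(J_i)$ are $\Del$, then $\bigwedge\Gamma_0+\bigwedge\Gamma_1$ holds in $I$ and hence in $I'$.
So (\ref{tr_two}) follows from Lemma \ref{compact}.
Item (\ref{tr_seq}) follows in the same way, using $\mathsf{ex}$.

For (\ref{tr_omega}), consider $J_0<J_1<\cdots$.
The downset of $\Dscr$ generated by $\{\Th(J_n):n\geq k\}$ has a constant value $e$ for large $k$.
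After applying (\ref{tr_two}) finitely often, we may assume that it has this value for all $k$.
It suffices to find a low sequence $H_0<H_1<\cdots$ in $I'$ such that each member of $e$ is included in infinitely many $\Th(H_m)$.

The set $P:=\{(F,\varphi):\varphi\in d_F\in e\}$ is $\Pii$ by (\ref{second_order}).
We look for the sequence together with integers $m(F,j)\geq j$.
The requirement indexed by $(F,\varphi)$ is that $H_{m(F,j)}\models\varphi$ for all $j$.
Given a $\Del$ subset of $P$, let $\Gamma$ consist of the conjunctions of its nonempty sections.
Then $\fup\Gamma$ holds in $I$ and hence in $I'$, so these requirements can be met together.
Lemma \ref{compact} completes the proof.
\end{proof}

\section{A fixed point lemma} \label{fixed:sec}

This section contains the argument which will rule out a winning strategy for our opponent in the game of Section \ref{build:sec}.

\begin{definition}
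A \emph{source} is a triple $(V,t,z)$ such that $V\subseteq\omega^\omega$, $t$ assigns to each $k\in V$ a downset of atoms of $\Psi$,
and both $V$ and the relation ``$\psi\in t(k)$'' are $\Del(z)$.
\end{definition}

We interpret sequence formulas in a source by letting $k$ satisfy the atoms in $t(k)$ and taking closures in $V$ with respect to $\tau^z_\eta$.
This defines downsets $\tp_\xi(k)$ for $\xi<\lambda$, and satisfaction is uniformly $\Sig(z)$.

Fix an upward closed set $\Uscr\subseteq\Tscr$ such that membership of $d$ in $\Uscr$ depends only on the atoms in $d$.
Put $Z:=\{y\in Y:\tp_0(y)\in\Uscr\}$.
Since $\Uscr$ has finitely many minimal elements, $Z$ is $\Sig$.

\begin{lemma} \label{fixed}
Assume that $Z$ is a $G_\delta$ in $\tau_0$, and let $(V,t,z)$ be a source such that $t$ takes values in $\Uscr$.
Let $N$ be rich, let $s\in N$, and suppose that the set $O$ of low elements of $Z\cap[s]\cap Y_N$ is nonempty.
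Suppose also that
\begin{equation} \label{start}
\text{for all $y\in O$, $n<\omega$, and $k\in V$, some $y'\in[y\restr n]$ has $\tp_0(k)\subseteq\tp_0(y')$.}
\end{equation}
If $G$ is comeager in $O$ and $\sigma:G\to V$ is $\tau_0$-continuous, then some $y\in G$ satisfies every atom in $t(\sigma(y))$.
\end{lemma}

\begin{proof}
By Lemma \ref{baire}, we may assume that $\sigma$ is continuous at every level.
For $w\in Z$, define
\[
T_\zeta(w):=\{d\in\Tscr: w\in\cl_\zeta\{w'\in Z:d\subseteq\tp_\zeta(w')\}\}.
\]
For $w\in V$, make the same definition with $V$ in place of $Z$.
Then $T_\zeta(w)$ is a downset of $\Tscr$ which contains $\tp_\zeta(w)$ and decreases as $\zeta$ grows.

Let $e$ be a downset of $\Tscr$.
The condition $T_\zeta(w)\subseteq e$ is open at level $\zeta$, since $\Tscr\setminus e$ has finitely many minimal elements.
The condition $e\subseteq T_\zeta(w)$ is closed at level $\zeta$.
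By (\ref{second_order}) it is $\Sig$ in the relevant oracle, and so it is open at level $\zeta+1$.

\begin{claim} \label{TL}
Suppose that $w\in Z\cup V$, $y\in O$, and $\tp_\xi(w)\subseteq\tp_\xi(y)$.
Then $\tp_\zeta(w)\subseteq\tp_\zeta(y)$ and $T_\zeta(w)\subseteq T_\zeta(y)$ whenever $\xi\leq\zeta<\lambda$.
\end{claim}

\begin{proof}
The first inclusion holds because $\den{\fnear_\eta\Gamma}_{\xi+\delta}=\den{\fnear_{\delta+\eta}\Gamma}_\xi$.
Let $d\in T_\zeta(w)$.
Among the members of $\Uscr$ which include $d$ there are finitely many minimal ones, and for one of these, say $d'$, we have $w\in\cl_\zeta\den{d'}_\zeta$.
For each $\Del$ set $\Gamma\subseteq d'$, the formula $\fnear_0\Gamma$ is in $\tp_\zeta(w)$ and hence in $\tp_\zeta(y)$.
By Lemma \ref{compact}, every basic $\tau_\zeta$-neighborhood of $y$ meets $\den{d'}_\zeta\subseteq Z$.
Thus $d\in T_\zeta(y)$.
\end{proof}

Call $(\zeta,y)$ \emph{good} if $y\in G$ and $T_\zeta(\sigma(y))\subseteq T_\zeta(y)$.
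By (\ref{start}), $(0,y)$ is good for every $y\in G$.
Choose a good pair $(\eta,y_0)$ for which $e:=T_\eta(y_0)$ is minimal.
Take a $\tau_\eta$-open set $U$ with $y_0\in U\subseteq[s]$ such that $T_\eta(y)\subseteq e$ on $U\cap Z$ and $T_\eta(\sigma(y))\subseteq e$ on $U\cap G$.
For $\eta\leq\zeta<\lambda$, put
\[
C_\zeta:=\{y\in U\cap Z\cap Y_N:\text{every $y\restr n$ is low and }T_\zeta(y)=e\}.
\]
These sets decrease, and $C_\zeta$ is a $G_\delta$ in $\tau_\zeta$ and hence completely metrizable.
We will use three observations.
\begin{enumerate}
\item[(a)] If $\zeta\geq\eta$, $y\in U$, and $(\zeta,y)$ is good, then $y\in C_\zeta$.
\item[(b)] If $y\in C_\zeta$ and $d\in e$, then every $\tau_\zeta$-neighborhood of $y$ contains a $y'\in G\cap U$ with $d\subseteq\tp_\zeta(y')$.
\item[(c)] If $w\in C_\zeta$, then the points $y'\in G\cap U$ with $\tp_\zeta(w)\subseteq\tp_\zeta(y')$ form a $\tau_\zeta$-dense subset of $C_\zeta$.
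They belong to every $C_{\zeta'}$ which contains $w$.
\end{enumerate}
Here (a) is the minimality of $e$.
For (b), a basic neighborhood of $y$ inside $U$ meets $Z\cap\den d_\zeta$ in a nonempty set which is $\Sig$ in a low position from $N$.
By Gandy's theorem and richness, its low elements trace a nonempty open subset of $O$, which meets $G$.
Item (c) follows from (b) and Claim \ref{TL}.

We now prove by induction that every $C_\zeta$ is nonempty.
We have $y_0\in C_\eta$.

Suppose that $C_\zeta\neq\emptyset$, and let $\Delta:=\{\tp_{\zeta+1}(w):w\in C_\zeta\}$, a countable set.
For $d\in\Delta$, the condition $d\in T_{\zeta+1}(y)$ defines a dense $G_\delta$ subset of $(C_\zeta,\tau_\zeta)$, by (c) and Lemma \ref{metric}.
So there is a $y\in C_\zeta$ with $\Delta\subseteq T_{\zeta+1}(y)$.
By (c) and Claim \ref{TL}, we may take $y\in G$.

Let $d\in T_{\zeta+1}(\sigma(y))$ and put $e':=T_\zeta(\sigma(y))\subseteq e$.
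Since the condition $T_\zeta(k)=e'$ is open at level $\zeta+1$, some $k\in V$ satisfies it and has $d\subseteq\tp_{\zeta+1}(k)$.
Then $\tp_\zeta(k)\in e$.
By (b) and continuity, there is a $y'\in G\cap U$ such that
\[
\tp_\zeta(k)\subseteq\tp_\zeta(y')\qquad\text{and}\qquad T_\zeta(\sigma(y'))\subseteq e'.
\]
Claim \ref{TL} gives $e'\subseteq T_\zeta(y')$, so $(\zeta,y')$ is good and $y'\in C_\zeta$.
Hence $d\subseteq\tp_{\zeta+1}(y')\in\Delta$, and so $d\in T_{\zeta+1}(y)$.
We have shown that $(\zeta+1,y)$ is good, and therefore $y\in C_{\zeta+1}$.

Next let $\zeta$ be a limit ordinal with $\eta<\zeta\leq\lambda$, and suppose that the earlier sets are nonempty.
By (c), they form an inverse system of completely metrizable spaces in which the bonding maps are continuous and have dense range.
The Mittag-Leffler theorem \cite[II.3.5]{bourbaki} says that a sequence of this kind has nonempty inverse limit.
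Applying it along a cofinal sequence and then using (c), we obtain
\begin{equation} \label{ML}
y\in G\cap\bigcap_{\eta\leq\xi<\zeta}C_\xi.
\end{equation}
Suppose that $\zeta<\lambda$ and $d\in T_\zeta(\sigma(y))$.
Choose $k\in V$ with $T_\eta(k)\subseteq e$ and $d\subseteq\tp_\zeta(k)$.
For $\eta\leq\xi<\zeta$ we have $\tp_\xi(k)\in e$, so (b) and Claim \ref{TL} give $y\in\cl_\xi(Z\cap\den d_\zeta)$.
It follows that $d\in T_\zeta(y)$.
Thus $(\zeta,y)$ is good and $y\in C_\zeta$, which completes the induction.

Finally, take $y$ as in (\ref{ML}) for $\zeta=\lambda$.
The set of atoms $t(\sigma(y))$ belongs to $T_\eta(\sigma(y))\subseteq e$, and hence to $T_\xi(y)$ for every $\xi<\lambda$.
Since the interpretation of an atom does not depend on the level, Lemma \ref{low_closure} shows that $y$ satisfies all of these atoms.
\end{proof}

\section{Building Borel embeddings} \label{build:sec}

Our goal in this section is a converse to Proposition \ref{invariance}.
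For the sake of the induction, we prove it for families of intervals.

\begin{theorem} \label{compare}
Let $I'$ be a low interval, and let $\Ascr$ be an analytic set of intervals $I$ with $\Th(I)\subseteq\Th(I')$.
There is a Borel map $(I,a)\mapsto f_I(a)$ such that $f_I$ embeds $X\cap I$ into $X\cap I'$ for each $I\in\Ascr$.
\end{theorem}

\begin{proof}
We call such a map a \emph{Borel family of embeddings}.
By selection, if the index set is covered by countably many coanalytic sets, it suffices to treat analytic subsets of each one separately.

The well-founded set $\Dscr$ is the same in all forcing extensions.
We prove by induction on $D\in\Dscr$ that the theorem holds for $\Th(I')=D$ \emph{in every set forcing extension}.
Work in any such extension.
We may assume that $\Ascr$ is Borel and that $I'$ meets $X$.

Call an interval \emph{full} if it is a low subinterval of $I'$ with theory $D$.
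For full $J$, let $E(J)$ be the downset of $\Dscr$ generated by the theories of the low subintervals of $J$ which are not full.
Replacing $I'$ by a full $J$ with $E(J)$ minimal, we may assume that $E(J)$ has the same value $E$ for all full $J$.
Put
\[
B:=\{J:\Th(J)\notin E\}.
\]
This family is $\Sig$, and its low members inside $I'$ are exactly the full intervals.
An empty interval is not full, so by Proposition \ref{invariance} every member of $B$ meets $X$.
The induction hypothesis enters only through the following claim.

\begin{claim} \label{pieces}
Let $M$ be a model containing $I'$.
Let $P$ be an analytic set of pairs $(J,H)$ such that $J$ is trivial or outside $B$, $H\subseteq I'$ is low and generic over $M$, and $\Th(J)\subseteq\Th(H)$.
Then there is a Borel family of embeddings $X\cap J\to X\cap H$ indexed by $P$.
\end{claim}

\begin{proof}
If $J$ is trivial, we only need to choose a point of $X\cap H$ when there is one.
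Such a point then exists in $M[H]$, so Lemma \ref{generic} applies.

If $J\notin B$, there is a $d\subsetneq D$ such that $\Th(J)\subseteq d$ and $H$ has a low subinterval with theory $d$.
Indeed, we can use $H$ itself if it is not full, and $E(H)=E$ if it is.
The low intervals with theory $d$ form a Borel set in $M$, so such a subinterval exists if and only if one exists in $M[H]$.
By Lemma \ref{generic}, this is a Borel condition on $H$.
We may therefore assume that $d$ is fixed.

Choose a low $I_d\in M$ with theory $d$.
By induction, there is a Borel family of embeddings $X\cap J\to X\cap I_d$.
By elementarity, the theorem for $d$ also holds in the forcing extension $M[H]$, which computes lowness and theories correctly.
Hence $M[H]$ contains a code for a Borel embedding $X\cap I_d\to X\cap H$.
Being such a code is a coanalytic condition, so the code is correct and can be chosen as a Borel function of $H$ by Lemma \ref{generic}.
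Now compose.
\end{proof}

\medskip
\noindent\emph{Case 1: there are no full intervals $H_0<H_1$.}

Let $I\in\Ascr$.
By Lemma \ref{transfer}(\ref{tr_two}), there are no $J_0<J_1$ in $B$ inside $I$.
Consider $I$ together with the members of $B$ inside it.
The union of their left cuts is $\Sig(I)$, and it is included in the intersection of their right cuts, which is $\Pii(I)$.
Interpolate a $\Del(I)$ set and apply the recursion (\ref{digits}) to it.
One of the two cuts determined by the resulting point lies between the union and the intersection.
By selection, we obtain such a cut $c$ as a Borel function of $I$.
It splits $I$ into intervals $I^-<I^+$, and no subinterval of $I^-$ which ends strictly before $c$ is in $B$.
The symmetric statement holds for $I^+$.

Only countably many pairs $(\Th(I^-),\Th(I^+))$ occur.
By Lemma \ref{transfer}(\ref{tr_two}), we may thus assume that there are fixed low $H^-<H^+$ in $I'$ with $\Th(I^\pm)\subseteq\Th(H^\pm)$ for all $I\in\Ascr$.
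By symmetry, it suffices to embed $X\cap I^-$ into $X\cap H^-$.
In a Borel way, write $I^-$ as a union of intervals $J_0<J_1<\cdots$, each of which is trivial or outside $B$.

For each $I$, the downsets of $\Dscr$ generated by $\{\Th(J_n):n\geq k\}$ have a constant value $e$ from some $k$ on.
There are countably many possibilities for $(\Th(J_0),\ldots,\Th(J_{k-1}),e)$.
For each one which occurs, Lemma \ref{transfer}(\ref{tr_omega}) provides low $H_0<H_1<\cdots$ in $H^-$
such that $\Th(J_n)\subseteq\Th(H_n)$ for $n<k$ and each member of $e$ is included in infinitely many $\Th(H_m)$.
The conditions
\[
\Th(J_n)\subseteq\Th(H_n)\quad(n<k),\qquad \Th(J_n)\in e\quad(n\geq k)
\]
are coanalytic in $I$, so we may assume that they hold throughout $\Ascr$ for one fixed choice of $k$, $e$, and the $H_m$.
Selection now gives Borel functions $m_0(I)<m_1(I)<\cdots$ with $\Th(J_n)\subseteq\Th(H_{m_n(I)})$.
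Apply Claim \ref{pieces}, using a model which contains every $H_m$.

\medskip
\noindent\emph{Case 2: there are full intervals $H_0<H_1$.}

By Lemma \ref{transfer}(\ref{tr_two}), every full interval contains such a pair, so its full subintervals form a $1$-large family.
Let $\alpha$ be least such that the full subintervals of some full interval do not form an $\alpha$-large family, and replace $I'$ by that interval.
Then $1<\alpha\leq\gamma+1$.
By minimality, $\alpha$ is not a sum of two smaller ordinals, so it is infinite and indecomposable.
Put
\[
\Uscr:=\{d\in\Tscr:\fbig_\alpha\in d\text{ and }\{\varphi:\fall\varphi\in d\}\notin E\}.
\]
Since $\Th(y(n))$ is eventually constant for each $y$, the associated set is
\[
Z=\{y\in\Omega_\alpha:y(n)\in B\text{ for all }n\}.
\]
It is a $G_\delta$ in $\tau_0$.
It meets $[\langle I'\rangle]$, because inside any full interval we can find another which avoids a given $\alpha$-small family.
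Let $A_0:=\{x\in Y:x(0)\in\Ascr\}$.

\begin{claim} \label{limits}
If $x\in Z\cap A_0$, then $\lim x\notin B$.
\end{claim}

\begin{proof}
Otherw	ise Lemma \ref{transfer}(\ref{tr_seq}) gives a low $y\in\Omega_\alpha$ with $y(0)\subseteq I'$ and $\lim y\in B$.
The full subintervals of $y(0)$ form a $\Sig(y\restr1)$ family which contains $\lim y$.
By Lemma \ref{omega}(\ref{fusion}), this family is $\alpha$-large, contrary to the choice of $\alpha$.
\end{proof}

Our next step is to summarize all of the orders in $\Ascr$ by a single source.

\begin{claim} \label{source}
There are a Borel $\alpha$-resolution, a Borel family $B'\supseteq B$, a Borel injection $\kappa:Y\to\omega^\omega$, and a source $(V,t,z)$ with the following properties.
Here $R$ is the set of branches in $A_0$ with all terms in $B'$.
\begin{enumerate}
\item $V=\kappa[R]$, and $\kappa(x)(n)$ depends only on $x\restr(n+1)$.
\item \label{source_atoms} For $x\in R$, we have $\lim x\notin B$, and $t(\kappa(x))$ is in $\Uscr$ and contains every atom true of $x$.
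\item \label{source_ex} If $k\in V$ and $\Gamma\subseteq\tp_0(k)$ is $\Del$, then $\fex\Gamma\in D$.
\end{enumerate}
\end{claim}

\begin{proof}
Consider each of the countably many $\Del$ sets $\Gamma$ with $\fex\Gamma\notin D$.
Then $\den\Gamma_0$ is disjoint from $A_0$.
Its definition is a well-founded tree of intersections and closures, with atoms at the leaves.
Write $S_u$ for the $\Sig$ set defined at the node $u$.
Working away from the root, we choose Borel sets $S^*_u\supseteq S_u$, starting with $Y\setminus A_0$.
\begin{itemize}
\item If $S_u=\bigcap_vS_v$, use Novikov separation to get $\bigcap_vS_v^*\subseteq S_u^*$.
\item If $S_u=\cl_\eta S_v$, use Lemma \ref{separate} to get $S_v^*\in\mathbf P_\eta$ with $S_v^*\subseteq S_u^*$.
\end{itemize}
Only countably many cylinders are used in building these members of the classes $\mathbf P_\eta$.
List them, together with countably many cylinders which separate the points of $Y$.
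Let $\kappa(x)(n)$ record whether $x$ belongs to each of the first $n$ cylinders whose length is at most $n+1$.
Then each of the chosen sets in $\mathbf P_\eta$ is the preimage under $\kappa$ of a $\boldsymbol\Pi^0_{1+\eta}$ set.

Let $d\in\Uscr$ be a downset of atoms with $\{\varphi:\flim\varphi\in d\}\in E$.
Define $W_d$ to be the set of $x$ such that every atom true of $x$ is in $d$, and $x\in S_u^*$ for every leaf $u$ whose atom is in $d$.
These countably many sets are coanalytic.
By Claim \ref{limits}, they cover $Z\cap A_0$: take $d$ to be the set of atoms true of $x$.

Hence no element of the analytic set $A_0\setminus\bigcup_dW_d$ with all terms in $B$ belongs to $\Omega_\alpha$.
By Lemma \ref{omega}(\ref{resolve}), there is a Borel resolution of which no such element is a branch.
By reflection, this remains true when $B$ is enlarged to a suitable Borel family $B'$.
Now $R$ is a Borel subset of $\bigcup_dW_d$.
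Put $V:=\kappa[R]$, and select $t$ in a Borel way so that $x\in W_{t(\kappa(x))}$ for $x\in R$.
This gives the first two properties.

Choose $z$ so that $V$ and $t$ are $\Del(z)$, as are the $\boldsymbol\Pi^0_{1+\eta}$ sets above and all sets used to build them.
Each such $\boldsymbol\Pi^0_{1+\eta}$ set is then $\tau^z_\eta$-closed.
By induction from the leaves, the subset of $V$ defined at a node $u$ is contained in $\kappa[S_u^*]$.
At the root it is therefore empty, which proves (\ref{source_ex}).
\end{proof}

We now define a game.
In it, player II offers increasing families of intervals, and a member of each family is picked using a Cohen real which the players build together.
As in the usual game formula for category quantifiers, this allows all moves to come from countable sets.

Fix a model $M$ containing $I'$.
Let $\delta_n:=0$ if $\alpha=\omega$, and $\delta_n:=\beta_{n+1}$ otherwise.
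There is a Borel embedding of $\Qbb^{\beta_{n+1}}$ into $\Qbb\times2^{\delta_n}$; when $\alpha>\omega$, we embed $\Qbb^\omega$ into $2^\omega$ in each block of $\omega$ coordinates.
Also $\Qbb\times2^{\delta_n}\subseteq\Qbb^{1+\delta_n}$ and $1+\delta_n<\alpha$.
Using a fixed injection $\delta_n\to\omega$, each $v\in2^\omega$ determines an element $\bar v$ of $2^{\delta_n}$.
A \emph{condition} is a finite partial function $\omega\times\omega\to2$, viewed as a description of a sequence $g\in(2^\omega)^\omega$.

In round $n$, player II plays $(m_n,S_n,c_n)$ and player I answers with $(q_n,k_n,c_n')$, where:
\begin{itemize}
\item $m_0<m_1<\cdots$ are integers, $q_n\in\Qbb$, and $k_n\in\omega$;
\item $c_0\subseteq c_0'\subseteq c_1\subseteq\cdots$ are conditions, and the domain of $c_n$ includes $n\times n$;
\item $S_n\in M$ is a Borel map from $(2^\omega)^{m_n}\times\Qbb\times2^\omega$ to positions.
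\end{itemize}
Define $s_0(g):=\langle I'\rangle$ and $s_{n+1}(g):=S_n(g\restr m_n,q_n,g(m_n))$.
Player II must obey one further rule.
Suppose that $q,q'\in\Qbb$ and that each of $w\cat v$ and $w\cat v'$ is Cohen over $M$ and consistent with $c_n$.
Then:
\begin{itemize}
\item $S_n(w,q,v)$ properly extends $s_n(w)$ and its last term is full;
\item if $(q,\bar v)<(q',\bar v')$, the last term of $S_n(w,q,v)$ is to the left of the last term of $S_n(w,q',v')$.
\end{itemize}
A player with no legal move loses.
An infinite play determines $g:=\bigcup_nc_n$ and $k:=\langle k_n:n<\omega\rangle$.
Player II wins if $k\notin V$, or if $\bigcup_ns_n(g)$ is an element of $Y$ which is low, is generic over $M$, and satisfies every atom in $t(k)$.
This is a Borel condition, because $\Sig$ sets have Borel traces on the low points.
The game is therefore determined \cite{martin}.

\begin{claim} \label{II_wins}
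Player II has a winning strategy.
\end{claim}

\begin{proof}
Suppose instead that I has one.
Take a model $M'$ containing $M$ and the strategy, and let $g$ be Cohen over $M'$.
Let $N$ be the set of positions in $\bigcup_mM[g\restr m]$.
It is rich by $\Sig$ absoluteness.
Let $O$ be the set of low elements of $Z\cap[\langle I'\rangle]\cap Y_N$, which is nonempty.
Every term of an element of $O$ is full.

We first verify (\ref{start}).
Let $y\in O$, $n\geq1$, and $k\in V$.
If $\Gamma\subseteq\tp_0(k)$ is $\Del$, then $y(n-1)\models\fex\Gamma$ by Claim \ref{source}.
So $[y\restr n]$ meets $\den\Gamma_0$ by Proposition \ref{invariance}, and Lemma \ref{compact} applies.

Next, the points which are generic over $M$ are comeager in $Y_N$.
To see this, consider pairs consisting of a $p\in N$ and finitely many indices for sets which are $\Sig$ in specified initial parts of $p$ and have a common point in $[p]$.
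Ordered by extension, they form a poset in $M[g]$.
Each dense subset of this poset determines a dense open subset of $Y_N$.
For comeager many $y$, the pairs true of $y$ thus form a generic filter over $M[g]$, from which $y$ can be recovered.

We now define \emph{certified} positions of each generation $n$, attaching to each one a play of $n$ rounds.
In generation $0$, we certify $\langle I'\rangle$ with the empty play.
Given a certified $s$ of generation $n$, consider all continuations of its play by one round in which I follows the strategy and $c_n'\subseteq g$.
Each produces a proper extension $s_{n+1}(g)\in N$ of $s$.
Certify those extensions which are minimal under inclusion, and attach to each one a continuation which produces it.
The positions of a single generation are pairwise incomparable.

We show by induction on $n$ that the points extending a certified position of generation $n$ are dense in $O$.
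Let $p\in N$ extend a certified $s$ of generation $n$, and let $A\subseteq Z\cap[p]$ be a nonempty $\Sig(p)$ set of low points.
Choose $m$ larger than all the $m_i$ in the play attached to $s$, and a Borel function $\dot p\in M$, such that $p=\dot p(g\restr m)$.
For $w\in(2^\omega)^m$, let $A(w)$ be the set of low points of $Z\cap[\dot p(w)]$ satisfying the definition of $A$ with parameter $\dot p(w)$.

The set of $w$ for which $\dot p(w)$ extends $s_n(w)$ and $A(w)\neq\emptyset$ is analytic, belongs to $M$, and contains $g\restr m$.
It therefore contains every $w$ which is Cohen over $M$ and consistent with some fixed condition $c\subseteq g$.
Apply Lemma \ref{omega}(\ref{split}) to $A(w)$ and $\dot p(w)$, using the indices $(q,\bar v)\in\Qbb^{1+\delta_n}$.
This gives a $C$-measurable function of $(w,q,v)$ in $M$.
It agrees with a Borel function $S\in M$ whenever $w\cat v$ is Cohen over $M$.

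Then $(m,S,c_n)$ is a legal move for every sufficiently long $c_n$ which extends $c$ and the conditions already played.
The conditions in I's replies are dense below a condition contained in $g$, so one of them is contained in $g$.
The position $p'$ produced by this round extends $p$ and satisfies $A\cap[p']\neq\emptyset$.
It also extends a certified position of generation $n+1$.
Since $N$ is rich, this proves density.

Let $G$ be the comeager set of $y\in O$ which are generic over $M$ and extend certified positions of all generations.
Each $y\in G$ determines a play in which I follows the strategy, the conditions have union $g$, and $\bigcup_ns_n(g)=y$.
Let $\sigma(y)$ be the sequence $k$ from this play.
The map $\sigma$ is $\tau_0$-continuous.
Since I wins, $\sigma(y)\in V$ and $y$ fails to satisfy some atom in $t(\sigma(y))$, for every $y\in G$.
This contradicts Lemma \ref{fixed}.
\end{proof}

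It remains to turn II's strategy into embeddings.
Let $M'$ be a model containing $M$ and the strategy.
We will need the following observation.
Given a finite tuple $w$ which is Cohen over $M'$ and a finite condition on $v$, there is a map
\begin{equation} \label{copies}
u\mapsto v(u)\qquad(u\in2^{\delta_n})
\end{equation}
such that each $v(u)$ obeys the condition and is Cohen over $M'[w]$, and $u\mapsto\overline{v(u)}$ is strictly increasing.
Moreover, $v(u)$ is a Borel function of $w$ and $u$.

To see this, list the dense open sets of $M'[w]$ in a Borel way, and extend the condition in stages.
At stage $j$, reserve one unused coordinate of $\delta_n$, if $\delta_n>0$.
Then extend the condition off the reserved coordinates so that it forces membership in the $j$th dense open set, however the finitely many reserved coordinates are filled.
Arrange that infinitely many coordinates are reserved in each block of $\omega$ coordinates of $\delta_n$, so that the reserved set has order type $\delta_n$.
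Let $v(u)$ copy $u$ on this set and be $0$ wherever it remains undefined.

Now consider the tree obtained by starting from the positions $\langle I\rangle$ $(I\in\Ascr)$ and passing to children in the resolution.
We stop at a position when its last term is trivial or outside $B'$.
By recursion on length, and in a Borel way, we assign a full interval $H_p$ to each $p$ in this tree.
If $|p|=n+1$, we also assign a play according to the strategy which ends with II's move $(m_n,S_n,c_n)$,
and a tuple $w_p\in(2^\omega)^{m_n}$ which is Cohen over $M'$ and consistent with $c_n$.
To a root we assign $I'$, II's first move, and a fixed suitable tuple.

Let $p'$ be a child of $p$.
The value of $\pi_p$ on its last term gives an element $(q,u)$ of $\Qbb\times2^{\delta_n}$.
Take $v=v(u)$ as in (\ref{copies}) for $w_p$ and $c_n$, and let $H_{p'}$ be the last term of $S_n(w_p,q,v)$.
Let $k_n$ be the common value of $\kappa(x)(n)$ for $x\in[p]$.
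Player I may choose any $c_n'\supseteq c_n$.
So, by the genericity of $w_p\cat v$, there is a first $c_n'$ for which the condition in II's reply to $(q,k_n,c_n')$ is consistent with $w_p\cat v$.
Extend the play by these two moves, and use the observation again to extend $w_p\cat v$ to a suitable $w_{p'}$.
By the rules of the game, the intervals $H_{p'}$ lie inside $H_p$ and are ordered in the same way as the last terms of the children $p'$.

Each $I\in\Ascr$ is the union of disjoint pieces of two kinds, and we give each piece $J$ a host $H$.
If $J$ is the last term of a position $p$ at which we stopped, its host is the full interval $H_p$.
Otherwise $J=\lim x$ for some $x\in R$.
Along $x$ we have built a play won by II in which $k=\kappa(x)\in V$.
It produces a low $y$ which is generic over $M$ and satisfies every atom true of $x$.
The host of $J$ is then $\lim y=\bigcap_{n\geq1}H_{x\restr n}$.

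In both cases the pair $(J,H)$ satisfies the hypotheses of Claim \ref{pieces}; in the second case we use Claim \ref{source}(\ref{source_atoms}).
The hosts are ordered in the same way as the pieces.
The piece containing a point $a\in I$ and its host are Borel functions of $(I,a)$.
Gluing the embeddings supplied by Claim \ref{pieces} therefore gives the required Borel family.
\end{proof}

We can now derive the results stated in the introduction.
By Theorem \ref{HMS}, any countably many Borel linear orders $L_n$ are Borel isomorphic to sets $X\cap I_n$,
for a single choice of $\gamma$, $X$, and $r$ and for recursive intervals $I_n$.
Proposition \ref{invariance} and Theorem \ref{compare} show that
\begin{equation} \label{invariant}
L_m\text{ embeds into }L_n\iff\Th(I_m)\subseteq\Th(I_n),
\end{equation}
and that the embedding can be taken to be Borel when these conditions hold.
This proves Theorem \ref{main}.

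\begin{proof}[Proof of Theorem \ref{bqo_thm}]
An array has countable range.
So a bad array for Borel embeddability would give a bad array in $\Dscr$, which is impossible.

The countable ordinals provide $\aleph_1$ biembeddability classes.
For the upper bound, fix $\gamma$.
To a Borel set $X\subseteq2^\gamma$, assign the set of all interval formulas which hold in $K$ relative to a sufficiently strong oracle.
By Remark \ref{oracles}, this is a well-defined downset which depends only on the order type of $X$.
By (\ref{invariant}), it determines the class of $X$.

A downset is determined by a finite set, so it suffices to show that there are at most $\aleph_1$ formulas up to $\preceq$-equivalence.
Fix a countable bound on the subscripts.
By induction on $\rho<\omega_1$, the formulas of rank at most $\rho$ then form countably many classes.
Indeed, a set $\Gamma$ matters only through the downset it generates among formulas of lower rank, and there are countably many such downsets.
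\end{proof}

\begin{proof}[Proof of Theorem \ref{absolute}]
Working in $N$, choose $\gamma$, $X$, $r$, and Borel isomorphisms of $L$ and $L'$ with $X\cap I_0$ and $X\cap I_1$, together with their inverses.
By $\boldsymbol\Pi^1_1$ absoluteness, these remain isomorphisms outside $N$.
The theories of $I_0$ and $I_1$ are defined by $\Sig(r)$ and $\Pii(r)$ predicates of integers, so $N$ computes them correctly.
Now apply (\ref{invariant}) both in $N$ and in the universe.
\end{proof}

\section{Concluding remarks} \label{concluding:sec}

Theorem \ref{main} depends on linearity.
Let $T$ be an irrational rotation of the circle, and put $a\leq b$ if $b=T^na$ for some $n\geq0$.
This Borel partial order consists of continuum many incomparable copies of $\Zbb$, so it is isomorphic to the corresponding partial order on $\Rbb\times\Zbb$.
A Borel map into the latter which preserved both order and incomparability would make the orbit relation of $T$ smooth, which it is not.

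The theorem also fails for isomorphisms of linear orders.
By Harrison's construction \cite{harrison}, there is a uniform assignment of an $x$-recursive linear order $H_x$ to each $x\in\Rbb$,
such that $H_x$ has type $\omega_1^x\cdot(1+\Qbb)$ and no $\Del(x)$ descending sequence.
The Borel orders
\[
\sum_{x\in\Rbb}H_x\qquad\text{and}\qquad\sum_{x\in\Rbb}H_x\cdot(1+\Qbb)
\]
are isomorphic, since corresponding summands are.
The summands are the maximal countable convex sets, so every isomorphism maps summands onto summands.
A Borel isomorphism would be $\Del(x)$ for some $x$, and its inverse would produce a $\Del(x)$ descending sequence in $H_x$.

Finally, Claim \ref{II_wins} uses Borel determinacy, and we obtain no useful bound on the complexity of a code for the embedding.
We do not know whether Theorem \ref{main} remains true in a model of set theory without the Power Set Axiom,
or whether the first assertion of Theorem \ref{bqo_thm} is provable in second order arithmetic.

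\end{document}
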